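\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{LEMME}[THM]{Lemma}
\theoremstyle{remark}
\newtheorem{REM}[THM]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\A}[1]{{\bf (#1)}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\dd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\lU}{\underline U}
\newcommand{\uU}{\overline U}

\begin{document}

\title{An Evans--Krylov theorem for degenerate Kolmogorov equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Evans--Krylov theorem for concave or convex equations that are uniformly elliptic along a family of smooth vector fields, with a drift and H\"older coefficients. Under H\"ormander's condition, continuous viscosity solutions are classical, and they are $C^\infty$ when the equation is smooth. For H\"older continuous solutions, the second order estimates hold with no bracket condition at all. We deduce that the Bellman equation of the related controlled martingale problem has a unique bounded solution, which is classical, however the fields degenerate.
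\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}

Let $W$ be a $d$-dimensional Brownian motion and $\nu$ a control process. We start from the chain of $\R^d$-valued equations
\begin{equation}\label{SYST}
\begin{aligned}
dZ^1_t&=F_1(t,Z_t,\nu_t)\,dt+\sigma(t,Z_t,\nu_t)\,dW_t,\\
dZ^i_t&=F_i(t,Z^{i-1}_t,\dots,Z^n_t)\,dt,\qquad 2\le i\le n.
\end{aligned}
\end{equation}
For $n=2$, it describes a particle driven by a controlled random force, or an Asian option under uncertain volatility.

In the absence of control, Menozzi \cite{Men} proved that the martingale problem for \eqref{SYST} is well posed when $\sigma\sigma^*$ is continuous and uniformly elliptic and the matrices $D_{x_{i-1}}F_i$ are non-degenerate. He asked for Krylov estimates with measurable coefficients, as the missing step towards a strong theory of nonlinear degenerate equations. The present paper develops such a theory for scalar fully nonlinear equations.

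The Bellman equation of \eqref{SYST} has the form
\begin{equation}\label{EQ}
X_0u+H(x,Xu,X^2u)=0 ,
\end{equation}
where $Xu=(X_iu)_{1\le i\le d}$ and $X^2u=\frac12(X_iX_ju+X_jX_iu)_{1\le i,j\le d}$. Here $x$ includes the time variable, $X_1,\dots,X_d$ are the derivatives in the first component, $X_0=\partial_t+\sum_{i\ge2}F_i\cdot D_{x_i}$, and $H$ is convex and uniformly elliptic in its last argument. We study \eqref{EQ} for \emph{arbitrary} smooth vector fields $X_0,\dots,X_d$. This also covers sub-elliptic equations on Carnot groups and on sub-Riemannian manifolds. The question is whether the solutions are classical.

When $X_1,\dots,X_d$ span all space directions, the answer is the theorem of Evans \cite{Eva} and Krylov \cite{Kry87}, extended to H\"older coefficients by Safonov and by Caffarelli, see \cite{CC}. It rests on the Krylov--Safonov estimates \cite{KS}. For general degenerate Bellman equations, the theory in \cite{Kry80} asks for twice differentiable data and gives bounds on second derivatives, but not their continuity. Under H\"ormander's condition \cite{Hor} the linear theory is well developed, see \cite{RS,BZ}, and \cite{CHM} for the chain \eqref{SYST}. Without that condition, Kulik and Scheutzow \cite{KSch} obtain weak uniqueness for uncontrolled equations when the H\"older exponent of $\sigma$ exceeds $1/2$.

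Krylov--Safonov estimates for degenerate operators were long restricted to small ellipticity ratios \cite{GT,AT}. For the kinetic operator this restriction was removed in 2026, see Hao and Zhang \cite{HZ} and the exposition \cite{Six} of a proof found by an AI system. Particular cases are treated in \cite{Zhu,LMM}. These are zero order estimates for one operator whose noise fields commute. We know of no earlier Evans--Krylov theorem for non-commuting fields, even on the first Heisenberg group.

We prove three things.
\begin{itemize}
\item Under H\"ormander's condition, continuous viscosity solutions of \eqref{EQ} are classical, and $C^\infty$ if $H$ is smooth. This is a fully nonlinear version of H\"ormander's theorem.
\item The bracket condition is needed only to get H\"older continuity. Every H\"older continuous solution is classical, for any smooth fields, with constants that involve no non-degeneracy of the fields.
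\item Thanks to this uniformity, the Bellman equation with H\"older coefficients of any positive exponent satisfies the comparison principle and has a classical solution, for any bounded smooth fields.
\end{itemize}

The proof transfers the equation to a free nilpotent group of very high step. This is in the spirit of Rothschild and Stein \cite{RS}, but an exact lifting of that kind is not available without H\"ormander's condition. We use an approximate one, and absorb its error by inf- and sup-convolutions. This produces a supersolution and a subsolution on the group which differ by a high power of the scale. A blow-up argument, as in \cite{Sim,Ser}, then reduces the estimates to a Liouville theorem. In that theorem the upper layers of the group are removed one at a time, until only the Euclidean equation remains.

We also need a growth lemma on the group, which we prove in full. The logarithmic entropy in that proof is inspired by \cite{HZ,Six}. Their commutation with a heat flow is replaced by a scale by scale construction modelled on Uchiyama's decomposition of BMO \cite{Uch}.

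Section \ref{S2} contains the assumptions and the results. Section \ref{S3} introduces the model group and the lifting. The regularity estimates are derived in Section \ref{S4} and applied to the controlled martingale problem in Section \ref{S5}. The growth lemma is postponed to Section \ref{S6}.

\section{Assumptions and Main Results}\label{S2}

\subsection{Notations and Assumptions}

Let $\Omega\subset\R^m$ be open, $\Lambda\ge1$ and $\beta\in(0,1)$. We write $\mathcal E$ for the set of symmetric $d\times d$ matrices $a$ with $\Lambda^{-1}I\le a\le\Lambda I$, and
\[
\cM^-(M)=\inf_{a\in\mathcal E}a:M,\qquad \cM^+(M)=\sup_{a\in\mathcal E}a:M .
\]
For a word $I=(i_1,\dots,i_l)$ in the letters $0,\dots,d$, set $X_I=X_{i_1}\cdots X_{i_l}$. In the \emph{weight} $|I|$, the letter $0$ counts twice and the other letters once. Derivatives of non-smooth functions are taken along flows: $X_iu(x)=\frac{d}{ds}|_{s=0}\,u(e^{sX_i}x)$. H\"older spaces refer to the Euclidean distance.

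Solutions are understood in the viscosity sense \cite{CIL}. Thus $u$ is a supersolution if $X_0\phi+H(x,X\phi,X^2\phi)\le0$ at every point where a smooth function $\phi$ touches $u$ from below.

\begin{trivlist}
\item[\A{S}] The fields $X_0,\dots,X_d$ are smooth on $\Omega$, and bounded together with all their derivatives.
\item[\A{UE}] $|H(x,0,0)|\le\Lambda$, and
\[
H(x,p,M)-H(x,p',M')\le \cM^+(M-M')+\Lambda|p-p'| .
\]
\item[\A{R}] $|H(x,p,M)-H(y,p,M)|\le\Lambda|x-y|^\beta(1+|p|+|M|)$.
\item[\A{C}] $H$ is concave in $M$, or convex in $M$, or $d\le2$.
\item[\A{ND}] The fields $X_0,\dots,X_d$ and their iterated brackets span $\R^m$ at each point.
\end{trivlist}
Assumption \A{A} stands for \A{S}, \A{UE}, \A{R} and \A{C}. It does \emph{not} include \A{ND}. Since regularity is a local matter, the global bounds in \A{S} are no restriction in the first theorem.

\subsection{Main Results}

\begin{THM}\label{THM_R}
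Assume \A{A}. Let $u$ be a bounded continuous viscosity solution of \eqref{EQ} in $\Omega$, and let $D\subset\Omega$ be compact.
\begin{enumerate}
\item[(i)] If $u\in C^\beta(\Omega)$, then $X_Iu$ exists for $|I|\le2$, equation \eqref{EQ} holds at every point, and
\begin{equation}\label{EK}
\sum_{|I|\le2}\|X_Iu\|_{C^\gamma(D)}\le C\big(1+\|u\|_{C^\beta(\Omega)}\big).
\end{equation}
The exponent $\gamma>0$ depends only on $d,\Lambda,\beta$. The constant $C$ depends only on these, on $m$, on ${\rm dist}(D,\partial\Omega)$ and on finitely many of the bounds in \A{S}.
\item[(ii)] If \A{ND} holds, the same is true without assuming $u\in C^\beta$, and with $\|u\|_\infty$ on the right of \eqref{EK}. Then $\gamma$ and $C$ also depend on $D$ and on the fields.
\item[(iii)] If in addition $H$ is $C^\infty$, then in both cases $X_Iu$ exists and is continuous for every word $I$. Under \A{ND}, $u\in C^\infty(\Omega)$.
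\end{enumerate}
\end{THM}

We turn to the control problem. Let $V_0,\dots,V_d$ be time dependent vector fields on $\R^m$, smooth and bounded with all their derivatives in $(t,x)$. Let $\nu$ range over a compact metric space. Let $a^\nu(t,x)\in\mathcal E$, $b^\nu(t,x)\in\R^d$ and $f^\nu(t,x)\in\R$ be continuous in $\nu$ and bounded in $C^\beta(\R^{1+m})$ uniformly in $\nu$. Set
\[
L^\nu=V_0+\sum_{i=1}^db^\nu_iV_i+\sum_{i,j=1}^da^\nu_{ij}V_iV_j ,
\]
and consider
\begin{equation}\label{HJB}
\partial_tu+\sup_\nu\{L^\nu u+f^\nu\}=0\ \text{ in }(0,T)\times\R^m,\qquad u(T,\cdot)=u_T .
\end{equation}
This is \eqref{EQ} with $X_0=\partial_t+V_0$ and $X_i=V_i$.

A \emph{solution of the controlled martingale problem} from $(t,x)$ is a pair $(Z,\nu)$ on some filtered probability space, with $\nu$ progressively measurable, $Z$ continuous and adapted, and $Z_t=x$, such that $\varphi(s,Z_s)-\int_t^s(\partial_r+L^{\nu_r})\varphi(r,Z_r)dr$ is a martingale for every $\varphi\in C^{1,2}_b$.

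\begin{THM}\label{THM_M}
Let $u_T\in C^\beta(\R^m)$ be bounded. With no bracket condition, \eqref{HJB} has a bounded viscosity solution $u$, which is $C^\beta$ in $x$ and $C^{\beta/2}$ in $t$, with the following properties.
\begin{enumerate}
\item[(i)] Every bounded upper semicontinuous subsolution $v$ on $(0,T]\times\R^m$ with $v(T,\cdot)\le u_T$ satisfies $v\le u$, and symmetrically for supersolutions. In particular $u$ is unique.
\item[(ii)] The derivatives $V_iu$, $V_iV_ju$ and $(\partial_t+V_0)u$ exist and are locally H\"older continuous in $(0,T)\times\R^m$, and \eqref{HJB} holds at every point.
\item[(iii)] $u(t,x)=\sup\E\big[u_T(Z_T)+\int_t^Tf^{\nu_s}(s,Z_s)ds\big]$, the supremum being taken over all solutions of the controlled martingale problem from $(t,x)$.
\end{enumerate}
\end{THM}

\begin{REM}
Assumption \A{C} cannot be dropped, even for $X_i=\partial_i$ in dimension five \cite{NV}. Parts (i) and (ii) of Theorem \ref{THM_R} also give classical regularity when $H$ depends on $u$ in a H\"older way, in particular for scalar quasilinear equations. Indeed, the H\"older continuity of $u$ is either assumed or derived from \A{UE} and \A{ND} alone, and $u(x)$ can then be regarded as a coefficient.
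\end{REM}

\begin{REM}
Our results do not contain those of \cite{Men}, where the drift has limited smoothness and the diffusion is only continuous in space and measurable in time. Systems, and hence general forward--backward SDEs, are not treated here.
\end{REM}

\section{``Frozen'' group and approximate lifting}\label{S3}

\subsection{The model group}

Fix an even integer $N\ge4$. Let $\fg=\fg_1\oplus\dots\oplus\fg_N$ be the free Lie algebra on $Y_0,\dots,Y_d$, graded by the weight, modulo the brackets of weight larger than $N$. Let $G$ be the associated simply connected group, with identity $e$, dilations $\delta_r$ and homogeneous dimension $Q\ge3$. We use exponential coordinates and view the $Y_i$ as left invariant fields. The coordinate along $Y_0$ is written $t(g)$. It satisfies $Y_0t=1$ and $Y_it=0$ for $i\ge1$.

We choose a symmetric subadditive homogeneous norm $|\cdot|$, smooth away from $e$ \cite{HS}. We put $\dd(g,h)=|g^{-1}h|$, write $B(g,r)$ for the open balls, and set $B_r=B(e,r)$. The Euclidean norm in coordinates is $|\cdot|_E$. We fix $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/2}$.

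Let $\cP_k$ denote the polynomials of weighted degree at most $k$. We use two facts from \cite[Chapter 1]{FS}. First, a smooth function with $Y_If(e)=0$ for all $|I|\le k$ is $O(|g|^{k+1})$. Second, $\cP_k$ is dual to the space of left invariant differential operators of weight at most $k$. For $k\le N$, freeness implies that the $Y_I$, $|I|\le k$, form a basis of that space. Hence the values $Y_IP(e)$, $|I|\le k$, determine $P\in\cP_k$ and can be prescribed arbitrarily.

Define the extremal operators
\[
\cL^\pm\phi=Y_0\phi+\cM^\pm(Y^2\phi)\pm\Lambda|Y\phi| .
\]
The next estimate is proved in Section \ref{S6}. It will matter that the coefficient of $\omega$ is exactly one.

\begin{PROP}\label{OSC}
There are $\alpha_0\in(0,1)$ and $C$, depending only on $d,N,\Lambda$, with the following property. Let $r\le1$ and $\omega,\kappa\ge0$. Let $\lU,\uU$ be bounded and continuous on $B_r$, with
\[
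\lU\le\uU\le\lU+\omega,\qquad \cL^-\lU\le\kappa,\qquad\cL^+\uU\ge-\kappa
\]
in the viscosity sense. Then $o(s):=\sup_{B_s}\uU-\inf_{B_s}\lU$ satisfies
\[
o(s)\le\omega+C(s/r)^{\alpha_0}\big(o(r)+\kappa r^2\big),\qquad 0<s\le r .
\]
\end{PROP}

\subsection{Lifting of the equation}

Let $\xi_I=X_I\,{\rm id}:\Omega\to\R^m$. For $x\in\Omega$, let $\Psi_x:G\to\R^m$ be the map with components in $\cP_N$ such that
\[
Y_I\Psi_x(e)=\xi_I(x),\qquad |I|\le N .
\]
Let $f$ be smooth. The chain rule expresses $Y_I(f\circ\Psi_x)(e)$ through the derivatives of $f$ at $x$ and the vectors $Y_J\Psi_x(e)$, where $J$ runs over the subwords of $I$. The same formula expresses $X_If(x)$ through the $\xi_J(x)$. Therefore $Y_I(f\circ\Psi_x)(e)=X_If(x)$ for $|I|\le N$.

From now on $x,y$ stay in a compact subset of $\Omega$ and $|g|\le r\le r_1$, where $r_1\le1$ is small enough for all points below to lie in $\Omega$. We have
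\begin{gather}
|\Psi_x(g)-x|\le C|g|,\qquad|\Psi_x(g)-\Psi_y(g)|\le C|x-y|,\label{L1}\\
|Y_I\Psi_x(g)-\xi_I(\Psi_x(g))|\le Cr^{N-1}\qquad\text{if }|I|\le2,\label{L2}\\
|\Psi_x(\exp(sY_i)g)-\Psi_{e^{sX_i}x}(g)|\le Cr^{N+1}\qquad\text{if }|s|\le r^{|i|},\label{L3}
\end{gather}
where $|i|$ is the weight of the letter $i$. The bounds \eqref{L1} are clear. In \eqref{L2}, the derivatives $Y_J$ of the difference vanish at $e$ when $|J|+|I|\le N$. In \eqref{L3}, the derivative $\partial_s^lY_J$ of each term at $(0,e)$ equals $X_i^l\xi_J(x)$ when $l|i|+|J|\le N$. The constants involve only upper bounds on the fields.

Dividing $u$ by a number $\cN\ge1$ replaces $H$ by $\cN^{-1}H(x,\cN p,\cN M)$, which again satisfies \A{A}. We may thus assume $|u|\le1$.

\begin{LEMME}\label{LIFT}
Assume \A{S} and \A{UE}, and let $u$ be a continuous solution of \eqref{EQ} with $|u|\le1$. Put $\rho=r^{N/2}$. Let $\omega$ bound the oscillation of $u$ on each closed Euclidean ball of radius $\rho$ centred in $\Psi_x(B_r)$. There are continuous functions $\lU,\uU$ on $B_r$, with values in $[-1,1]$, such that
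\[
\lU\le u\circ\Psi_x\le\uU\le\lU+\omega .
\]
If a smooth $\phi$ touches $\lU$ from below at $g_0$, then for some $z_0$ with $|z_0-\Psi_x(g_0)|\le\rho$,
\begin{equation}\label{LIFTEQ}
Y_0\phi(g_0)+H\big(z_0,Y\phi(g_0),Y^2\phi(g_0)\big)\le C(\omega+r^{N-2}).
\end{equation}
The symmetric inequality holds for $\uU$.
\end{LEMME}

\begin{proof}
Set $\pi(z,g)=3\rho^{-2}|z-\Psi_x(g)|^2$ and
\[
\lU(g)=\min_z\{u(z)+\pi(z,g)\},\qquad\uU(g)=\max_z\{u(z)-\pi(z,g)\},
\]
where $|z-\Psi_x(g)|\le\rho$. Both values lie between the minimum and the maximum of $u$ on that ball, which gives the stated inequalities. Let $z_0$ be a minimizer for $g_0$. Then $\pi(z_0,g_0)\le\min(\omega,2)$, so $z_0$ is interior to the ball.

For $\eta>0$ let $\Phi(z,g)=\phi(g)-\pi(z,g)-\eta|g-g_0|_E^2$. Near $(z_0,g_0)$ we have $\Phi(z,g)\le u(z)$, with equality at that point. The function $\Phi(z_0,\cdot)$ has a non-degenerate local maximum at $g_0$. By the implicit function theorem, the local maximum $\psi(z)=\max_g\Phi(z,g)$ is smooth near $z_0$, and it touches $u$ from below at $z_0$.

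Consider the fields $\hat X_i=X_i+Y_i$ on $\Omega\times G$. Since $\psi(z)-\Phi(z,g)$ has a local minimum at $(z_0,g_0)$, we have there $\hat X_i\Phi=X_i\psi$ for $0\le i\le d$, and $\hat X^2\Phi\le X^2\psi$. Hence
\[
\hat X_0\Phi+H(z_0,\hat X\Phi,\hat X^2\Phi)\le0 .
\]
For $|I|\le2$, \eqref{L2} gives
\[
|\hat X_I(z-\Psi_x(g))|=|\xi_I(z)-Y_I\Psi_x(g)|\le C\big(|z-\Psi_x(g)|+r^{N-1}\big).
\]
Thus $|\hat X_I\pi|\le C(\pi+\rho^{-2}r^{2N-2})\le C(\omega+r^{N-2})$ at $(z_0,g_0)$. We let $\eta\to0$ and use \A{UE}.
\end{proof}

\section{Derivation of the Evans--Krylov estimates}\label{S4}

\subsection{H\"older continuity under \A{ND}}\label{S41}

Let $u$ be a continuous solution with $|u|\le1$. On a compact neighbourhood of $D$, the brackets of weight at most some $s_0$ span $\R^m$. Put $n_0=2s_0+1$ and take $N=4n_0$.

Given $x$, choose $m$ such brackets forming a basis at $x$, and let $Z_1,\dots,Z_m\in\fg$ be the corresponding brackets of the $Y_i$. The map $\lambda\mapsto\Psi_x(\exp\sum\lambda_lZ_l)$ has an invertible differential at $0$, and $|\exp\sum\lambda_lZ_l|\le C|\lambda|^{1/s_0}$ for $|\lambda|\le1$. By the inverse function theorem and compactness, $\Psi_x(B_{r^2})$ contains the closed Euclidean ball of centre $x$ and radius $r^{n_0}$ for all small $r$, uniformly in $x$.

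Let $\varpi(D,\rho)$ be the largest oscillation of $u$ on a closed Euclidean ball of radius $\rho$ centred in $D$, and let $D_\rho$ be the closed $\rho$-neighbourhood of $D$. By \A{UE}, the pair of Lemma \ref{LIFT} satisfies the assumptions of Proposition \ref{OSC} with $\kappa=C$. Taking $s=r^2$ there, we get
\[
\varpi(D,r^{n_0})\le\varpi\big(D_{Cr},(r^2)^{n_0}\big)+Cr^{\alpha_0}.
\]
We iterate with $r,r^2,r^4,\dots$ The sets stay in $D_{2Cr}$, so the first term on the right tends to zero by uniform continuity. Hence $\varpi(D,r^{n_0})\le Cr^{\alpha_0}$.

So $u$ is locally H\"older continuous, with a bound that depends on $u$ only through $\|u\|_\infty$. After decreasing $\beta$ and shrinking $\Omega$, the case \A{ND} of Theorem \ref{THM_R} is reduced to the case $u\in C^\beta$.

\subsection{A Liouville theorem}

We recall the Euclidean result. Let $H=H(M)$ satisfy the ellipticity condition in \A{UE}, and \A{C}. Then viscosity solutions of $H(D^2v)=0$ in the unit ball of $\R^d$ are $C^{2,\bar\alpha}$ in the half ball, with norm at most $C(\|v\|_\infty+|H(0)|)$, where $\bar\alpha\in(0,1)$ and $C$ depend only on $d,\Lambda$. See \cite[Theorem 6.6]{CC}, and \cite[Chapter 4]{FR} for Nirenberg's case $d=2$.

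\begin{PROP}\label{LIOU}
Let $H=H(M)$ be as above and $0<\alpha<\min(\alpha_0,\bar\alpha)$. Let $U$ be a continuous viscosity solution of $Y_0U+H(Y^2U)=0$ on $G$, with $|U(g)|\le C(1+|g|)^{2+\alpha}$. Then $U\in\cP_2$.
\end{PROP}

\begin{proof}
\textbf{Step 1: differences.} For $h\in G$, the function $U'=U(h\,\cdot)$ solves the same equation. We claim that $w=U'-U$ satisfies
\begin{equation}\label{PUCCI}
Y_0w+\cM^-(Y^2w)\le0\le Y_0w+\cM^+(Y^2w).
\end{equation}
Let $\phi$ touch $w$ strictly from above. Near the contact point, maximize $U'(g)-\phi(g)-U(g')-|g-g'|_E^2/(2\eta)$. By \cite[Lemma 3.1 and Theorem 3.2]{CIL}, $|g-g'|_E^2/\eta\to0$ as $\eta\to0$. Moreover there are a limiting superjet $(p,S)$ of $U'-\phi$ at $g$ and a limiting subjet $(p,S')$ of $U$ at $g'$, with $p=(g-g')/\eta$ and
\[
S\xi\cdot\xi-S'\xi'\cdot\xi'\le3|\xi-\xi'|^2/\eta\quad\text{for all }\xi,\xi'.
\]
Take $\xi=\sum c_iY_i(g)$ and $\xi'=\sum c_iY_i(g')$. As the fields are smooth, the matrix $Y^2$ formed from the first jet is at most the one formed from the second, plus $C|g-g'|_E^2/\eta$ times the identity. The terms $Y_0$ differ by an amount of the same order. Subtracting the two viscosity inequalities gives the right half of \eqref{PUCCI}. The left half is symmetric.

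The inequalities \eqref{PUCCI} are invariant under dilations and left translations. So Proposition \ref{OSC}, with $\omega=\kappa=0$, gives for all $R>0$
\begin{equation}\label{KSR}
|w(g)-w(g')|\le C\big(\dd(g,g')/R\big)^{\alpha_0}\sup_{B_{3R}}|w|,\qquad g,g'\in B_R .
\end{equation}

\textbf{Step 2: the upper layers.} Let $2\le l\le N$. Suppose that $U$ is invariant under the normal subgroup $G_{>l}=\exp\bigoplus_{j>l}\fg_j$, as is the case for $l=N$. Fix $T\in\fg_l$. Since $\exp(sT)$ is central modulo $G_{>l}$,
\[
\Delta_sU(g):=U(g\exp(sT))-U(g)=U(\exp(sT)g)-U(g).
\]
Hence $\Delta_sU$ satisfies \eqref{KSR}. Consider the statement
\[
({\rm P}_\theta)\qquad\sup_{B_R}|\Delta_sU|\le CR^{2+\alpha}(|s|/R^l)^\theta\quad\text{for all }R\ge1,\ |s|\le R^l .
\]
It holds for $\theta=0$. If it holds for $\theta<1$, then \eqref{KSR} gives the same bound for $\Delta_s\Delta_sU$ with any exponent $\theta'\le\theta+\alpha_0/l$. Iterating the identity $2\Delta_sU=\Delta_{2s}U-\Delta_s\Delta_sU$ and writing $\sigma=|s|/R^l$, we obtain
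\[
\sup_{B_R}|\Delta_sU|\le CR^{2+\alpha}\sigma\Big(1+\sum_{j\ge0,\ 2^j\sigma\le1}(2^j\sigma)^{\theta'-1}\Big).
\]
For $\theta'\ne1$ this is $({\rm P}_{\min(\theta',1)})$. After finitely many steps we reach $({\rm P}_1)$, that is, $|\Delta_sU|\le C|s|R^{2+\alpha-l}$ on $B_R$.

If $l\ge3$, letting $R\to\infty$ gives $\Delta_sU=0$, so $U$ is invariant under $G_{>l-1}$. We may therefore descend to $l=2$. There $|\Delta_sU|\le C|s|R^\alpha$ on $B_R$ with $\alpha<\alpha_0$, and \eqref{KSR} shows that $\Delta_sU$ is constant.

\textbf{Step 3: the first layer.} Write $(\xi,\tau)\in\fg_1\times\fg_2$ for the first two layers of $g$. The constant value of $U(g\exp T)-U(g)$ is additive and continuous in $T\in\fg_2$. Hence $U(g)=v(\xi)+\ell(\tau)$ with $\ell$ linear. The function $\ell(\tau)$ is affine along the integral curves of each field $\sum_{i\ge1}c_iY_i$, so $Y^2\ell=0$. Also $Y_0\ell$ is a constant $c$. On functions of $\xi$ we have $Y^2=D^2$ and $Y_0=0$. Thus $H(D^2v)=-c$ in $\R^d$ in the viscosity sense. By the rescaled Euclidean estimate, the $\bar\alpha$-H\"older seminorm of $D^2v$ on the ball of radius $R$ is $O(R^{\alpha-\bar\alpha})$. So $v$ is a quadratic polynomial.
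\end{proof}

\subsection{Pointwise expansions}

\begin{PROP}\label{EXP}
Assume \A{A}, and let $u$ be a solution with $\|u\|_{C^\beta}\le1$. Let $k=2$, or let $k\ge3$ and $H$ be smooth. Fix $N$ with $N\beta\ge2k+2$. There are $\alpha\in(0,1)$ and $C$ such that each $x\in D$ has a polynomial $P_x\in\cP_k$, with coefficients bounded by $C$, satisfying
\begin{equation}\label{TAYLOR}
|u(\Psi_x(g))-P_x(g)|\le C|g|^{k+\alpha},\qquad g\in B_{r_1}.
\end{equation}
For $k=2$, the constants $\alpha$ and $C$ have the dependence stated for $\gamma$ and $C$ in Theorem \ref{THM_R}(i).
\end{PROP}

\begin{proof}
By \A{R} and the choice of $N$, the pair of Lemma \ref{LIFT} at scale $r$ satisfies $\uU-\lU\le Cr^{k+1}$, and \eqref{LIFTEQ} becomes
\begin{equation}\label{APPROX}
Y_0\phi+H(\Psi_x(g_0),Y\phi,Y^2\phi)\le Cr^{k+1}(1+|Y\phi|+|Y^2\phi|).
\end{equation}
We argue by induction on $k$. For $k=2$ take $\alpha<\min(\alpha_0,\bar\alpha,\beta)$. For $k\ge3$ take for $\alpha$ one third of the exponent obtained at order $k-1$.

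Let $E(r)=\inf_{P\in\cP_k}\sup_{B_r}|u\circ\Psi_x-P|$. It suffices to prove $E(r)\le Cr^{k+\alpha}$ for the radii $r=2^{-j}r_1$. Indeed, all norms on $\cP_k$ are equivalent. So the degree $i$ coefficients of the optimal polynomials at radii $r$ and $2r$ then differ by at most $Cr^{k+\alpha-i}$, and these polynomials converge to a suitable $P_x$.

\textbf{Step 1: blow-up.} Suppose that the bound fails along a sequence of points $x_n$. For $k=2$ we also let $u$, $H$ and the fields depend on $n$, with fixed bounds. Let $r_n$ be the largest dyadic radius with $E(r_n)>nr_n^{k+\alpha}$, so that $r_n\to0$. Let $P_n$ be optimal at radius $r_n$, and set
\[
\Theta_n=\frac{E(r_n)}{r_n^{k+\alpha}},\qquad\eps_n=\Theta_nr_n^{k-2+\alpha},\qquad W_n=\frac{(u\circ\Psi_{x_n}-P_n)\circ\delta_{r_n}}{\Theta_nr_n^{k+\alpha}} .
\]
We have $E(r)\le\Theta_nr^{k+\alpha}$ at all dyadic radii $r\ge r_n$. Comparing optimal polynomials as above, we see that the coefficients of $P_n$ are $O(\Theta_n)$, and that
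\begin{equation}\label{GROW}
\sup_{B_R}|W_n|\le CR^{k+\alpha}\quad(1\le R\le r_1/r_n),\qquad\inf_{P\in\cP_k}\sup_{B_1}|W_n-P|=1 .
\end{equation}

Fix $R$, and rescale in the same way the pair of Lemma \ref{LIFT} at radius $Rr_n$. We get functions $\underline W_n\le W_n\le\overline W_n\le\underline W_n+o(1)$ on $B_R$. For $g\in B_R$ put
\[
G_n(g,M)=\eps_n^{-1}\Big[Y_0P_n+H\big(\Psi_{x_n},YP_n,Y^2P_n+\eps_nM\big)\Big](\delta_{r_n}g).
\]
By \eqref{APPROX} and \A{UE}, if $\phi$ touches $\underline W_n$ from below at $g$, then
\begin{equation}\label{RESC}
Y_0\phi+G_n(g,Y^2\phi)\le o(1)\,(1+|Y\phi|+|Y^2\phi|),
\end{equation}
and symmetrically for $\overline W_n$.

\textbf{Step 2: the limit operator.} We claim that, along a subsequence and uniformly in $g\in B_R$,
\begin{equation}\label{DEC}
G_n(g,M)=H_n(g,M)+c_n(g)+o(1)(1+|M|),\qquad c_n\in\cP_{k-2},
\end{equation}
where $\cM^-(M)\le H_n(g,M)\le\cM^+(M)$ and $H_n$ converges locally uniformly to an operator $H_\infty(M)$. This operator satisfies the assumptions of Proposition \ref{LIOU}, and it is linear if $k\ge3$.

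For $k=2$, $Y_0P_n$ and $Y^2P_n$ are constant, and $YP_n$ varies by $O(\Theta_nr_n)$ on $B_{Rr_n}$. By \A{R} and \eqref{L1},
\[
|G_n(g,M)-G_n(e,M)|\le C_Rr_n^{\beta-\alpha}(1+|M|).
\]
We take $c_n=G_n(e,0)$ and $H_n(g,M)=G_n(e,M)-c_n$. These operators are uniformly Lipschitz and satisfy \A{C}, which passes to the limit.

For $k\ge3$, the induction hypothesis gives $E(r_n)\le Cr_n^{k-1+3\alpha}$, that is, $\Theta_n\le Cr_n^{2\alpha-1}$. It also shows that $P_n=P_n'+P_n''$, where $P_n'\in\cP_{k-1}$ has bounded coefficients and $P_n''$ is homogeneous of degree $k$ with coefficients $O(\Theta_n)$. Let $a_n=D_MH(x_n,YP_n(e),Y^2P_n(e))\in\mathcal E$. On $B_{Rr_n}$,
\begin{multline*}
H(\Psi_{x_n},YP_n,Y^2P_n)=H(\Psi_{x_n},YP_n',Y^2P_n')+a_n:Y^2P_n''\\
+O\big(\Theta_nr_n^{k-1}+\Theta_n^2r_n^{2k-4}\big).
\end{multline*}
The first term on the right has bounded derivatives, so it lies within $O(r_n^{k-1})$ of $\cP_{k-2}$. All these remainders are $o(\eps_n)$, because $\Theta_nr_n^{k-2-\alpha}\le Cr_n^\alpha$. Hence $G_n(\cdot,0)=c_n+o(1)$ with $c_n\in\cP_{k-2}$. Since $\eps_n\to0$, the function $H_n(g,M)=G_n(g,M)-G_n(g,0)$ converges to $a:M$, where $a=\lim a_n$. This proves the claim.

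\textbf{Step 3: conclusion.} The polynomials $c_n$ are bounded. Otherwise, along a subsequence, $c_n$ tends uniformly to $+\infty$ or to $-\infty$ on some fixed ball. In the first case take a translate and dilate of $\zeta$ supported in that ball. A fixed large multiple of it, plus a constant, touches the bounded function $\underline W_n$ from below inside the ball. This contradicts \eqref{RESC}. In the second case use $\overline W_n$.

By \eqref{RESC} and \eqref{DEC}, for large $n$ the pair $\underline W_n,\overline W_n$ satisfies the assumptions of Proposition \ref{OSC} on unit balls inside $B_R$, with $2\Lambda$ in place of $\Lambda$, $\kappa$ bounded and $\omega=o(1)$. So the $W_n$ are equicontinuous up to an error $o(1)$. A diagonal subsequence converges locally uniformly on $G$ to a continuous function $W$. By stability,
\[
Y_0W+H_\infty(Y^2W)+c=0,\qquad c=\lim c_n\in\cP_{k-2},
\]
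in the viscosity sense, and $W$ satisfies \eqref{GROW}.

If $k=2$, Proposition \ref{LIOU} gives $W\in\cP_2$. If $k\ge3$, the equation is linear with smooth coefficients. So $W$ is also a solution in the sense of distributions \cite{Ish}, and it is smooth by \cite{Hor}. The interior estimates that follow from hypoellipticity give, after scaling, $|Y_IW|\le C_IR^{k+\alpha-|I|}$ on $B_R$. Hence $Y_IW=0$ for $|I|>k$, and $W\in\cP_k$. In both cases this contradicts the second part of \eqref{GROW}.
\end{proof}

\subsection{Proof of Theorem \ref{THM_R}}

By Section \ref{S41} and normalization we may assume $\|u\|_{C^\beta}\le1$. Apply Proposition \ref{EXP} on a neighbourhood of $D$, and put $p_I(x)=Y_IP_x(e)$ for $|I|\le k$. In particular $p_\emptyset=u$.

By \eqref{L1} and \eqref{TAYLOR}, $|P_x-P_y|\le C(|x-y|^\beta+r^{k+\alpha})$ on $B_r$. The choice $r^{k+\alpha}=|x-y|^\beta$ shows that the $p_I$ are H\"older continuous with exponent $\gamma=\alpha\beta/(k+\alpha)$.

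Next let $y=e^{sX_i}x$ and $r=|s|^{1/|i|}$, with $s$ small. By \eqref{L3} and \eqref{TAYLOR}, $|P_y(g)-P_x(\exp(sY_i)g)|\le Cr^{k+\alpha}$ on $B_r$. If $|i|+|I|\le k$, it follows that
\[
p_I(y)=(Y_IP_x)(\exp sY_i)+O(r^{k+\alpha-|I|})=p_I(x)+s\,p_{iI}(x)+o(s).
\]
So $X_ip_I=p_{iI}$, and therefore $X_Iu=p_I$ for $|I|\le k$. For $k=2$ this is \eqref{EK}.

To check the equation, take $k=2$ and $\eta>0$. For small $r$, the function $\lU-P_x-\eta r^2\,\zeta\circ\delta_{1/r}$ attains its minimum inside $B_r$, since $|\lU-P_x|\le Cr^{2+\alpha}$. Using \eqref{APPROX} and letting $r\to0$, we get $X_0u+H(x,Xu,X^2u)\le C\eta$ at $x$. The function $\uU$ gives the opposite bound, and $\eta$ is arbitrary.

If $H$ is smooth, $k$ is arbitrary, so all the $X_Iu$ exist and are continuous. Continuous derivatives along flows are also derivatives in the sense of distributions. Under \A{ND}, each Euclidean derivative is locally a combination of the $X_I$ with smooth coefficients. Hence $u\in C^\infty(\Omega)$. \qed

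\section{Derivation of Theorem \ref{THM_M} from the Evans--Krylov estimates}\label{S5}

\subsection{Regularized equation}

Let $\eps\in(0,1)$. Mollify $a^\nu,b^\nu,f^\nu$ and $u_T$ at scale $\eps$, and add $\eps\Delta_xu$ to \eqref{HJB}. We obtain a uniformly parabolic Bellman equation with smooth bounded data. By \cite[Section 6.4]{Kry87}, it has a solution $u_\eps$ on $[0,T]\times\R^m$ which is bounded and uniformly H\"older continuous together with $\partial_tu_\eps$, $Du_\eps$ and $D^2u_\eps$. The maximum principle bounds $\|u_\eps\|_\infty$ uniformly in $\eps$.

Regard $V_{d+l}=\sqrt\eps\,\partial_l$, $1\le l\le m$, as additional noise fields. The regularized equation then has the form \eqref{EQ}, with $d+m$ noise fields, and it satisfies \A{A} \emph{uniformly in $\eps$}. This is where we use that Proposition \ref{EXP} involves no lower bound on the fields. In the next paragraph $V$ and $V^2$ refer to the enlarged family, and constants do not depend on $\eps$.

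\subsection{Uniform estimates}

Let $\mathcal I=[t_1,t_2]\subset[0,T]$ have length $\tau\le1$, and put
\[
\cN=1+\sup_{t\in\mathcal I}\|u_\eps(t,\cdot)\|_{C^\beta}<\infty,\qquad\psi_\eta(y)=(|y|^2+\eta^2)^{\beta/2}.
\]

\textbf{Step 1: regularity in time.} Let $t<t'$ in $\mathcal I$ and $\eta^2=t'-t$. Compare $u_\eps(s,y)$, for $s\in[t,t']$, with
\[
u_\eps(t',x)\pm\cN\big[\psi_\eta(y-x)+C\eta^{\beta-2}(t'-s)\big].
\]
This gives $|u_\eps(t,x)-u_\eps(t',x)|\le C\cN|t-t'|^{\beta/2}$.

\textbf{Step 2: second derivatives.} Fix $t$ in the interior of $\mathcal I$, and let $r^2={\rm dist}(t,\partial\mathcal I)$. The function $\tilde u(s,y)=u_\eps(t+r^2s,y)$, $|s|<1$, solves an equation of the same type. Its fields are $\partial_s+r^2V_0$ and $rV_i$, and its coefficients are $a^\nu$, $rb^\nu$, $r^2f^\nu$. Its $C^{\beta/2}$ norm is at most $C\cN$. So at any point $(0,x)$, Proposition \ref{EXP} gives \eqref{TAYLOR} with $k=2$ and constant $C\cN$.

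On $B_{r_1}$, the space component of the lifting map stays within $Cr$ of $x$. Hence $\tilde u\circ\Psi$ oscillates there by at most $C\cN r^\beta$. It follows that, for all $\rho\le r_1$, the non-constant coefficients of the polynomial in \eqref{TAYLOR} are at most $C\cN(\rho^{-2}r^\beta+\rho^\alpha)$. We choose $\rho=r_1r^{\beta/4}$ and set $\theta=\alpha\beta/8$. Then
\begin{equation}\label{D2}
h(t):=1+\sup_x\big(|Vu_\eps|+|V^2u_\eps|\big)(t,x)\le C\cN r^{2\theta-2}.
\end{equation}
Along the subgroup $\exp(\lambda Y_{d+l})$, the lifting map equals $(0,x+\lambda r\sqrt\eps\,e_l)$. On that curve the oscillation is at most $C\cN(r\sqrt\eps)^\beta$, and the same argument yields
\begin{equation}\label{VISC}
|\eps\Delta u_\eps(t,x)|\le C\cN\eps^\theta r^{2\theta-2}.
\end{equation}

\textbf{Step 3: regularity in space.} Let $w(t,x,y)=u_\eps(t,x)-u_\eps(t,y)$ and $\hat V_i=V_i(t,x)\cdot D_x+V_i(t,y)\cdot D_y$. Then $\hat V_Iw=V_Iu_\eps(t,x)-V_Iu_\eps(t,y)$. Subtracting the equations at $x$ and $y$ gives
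\[
\partial_tw+\hat V_0w+\cM^+(\hat V^2w)+C|\hat Vw|\ge-Ch(t)|x-y|^\beta .
\]
The fields and their derivatives are Lipschitz, so $|\hat V_I\psi_\eta(x-y)|\le C\psi_\eta(x-y)$ for $|I|\le2$. By the maximum principle, $w\le K(t)\psi_\eta(x-y)$, where $-K'=C(K+h)$ and $K(t_2)=\|u_\eps(t_2,\cdot)\|_{C^\beta}$. Letting $\eta\to0$ and using \eqref{D2}, we get
\[
\cN\le C\big(1+\|u_\eps(t_2,\cdot)\|_{C^\beta}\big)+C\tau^\theta\cN .
\]
The last term is absorbed if $\tau$ is small, independently of $\eps$. Going backwards from $T$ in finitely many steps, we bound $\sup_{t\le T}\|u_\eps(t,\cdot)\|_{C^\beta}$ uniformly in $\eps$.

\subsection{Comparison and representation}

The mollification changes the coefficients by $O(\eps^\beta)$. Together with \eqref{D2} and \eqref{VISC}, this shows that $u_\eps$ almost solves the \emph{original} equation:
\begin{equation}\label{ALMOST}
\Big|\partial_tu_\eps+\sup_\nu\{L^\nu u_\eps+f^\nu\}\Big|\le e_\eps(t):=C\eps^\theta\big(t\wedge(T-t)\big)^{\theta-1}.
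\end{equation}
Put $\eta_\eps=\int_0^Te_\eps+\|u_\eps(T,\cdot)-u_T\|_\infty$, which tends to zero.

Let $v$ be a subsolution as in (i). For $C$ large and any $\lambda>0$, the function
\[
u_\eps+\|u_\eps(T,\cdot)-u_T\|_\infty+\int_t^Te_\eps+\frac\lambda t+\lambda e^{C(T-t)}(1+|x|^2)^{1/2}
\]
is a strict $C^{1,2}$ supersolution. It dominates $v$ at $t=T$, near $t=0$ and for large $|x|$. By the definition of a subsolution, it dominates $v$ everywhere. Thus $v\le u_\eps+\eta_\eps$. Symmetrically, supersolutions are at least $u_\eps-\eta_\eps$.

Now $u_{\eps'}-\|u_{\eps'}(T,\cdot)-u_T\|_\infty-\int_t^Te_{\eps'}$ is such a subsolution. Hence $\|u_\eps-u_{\eps'}\|_\infty\le\eta_\eps+\eta_{\eps'}$, and $u_\eps$ converges uniformly. The limit $u$ is a viscosity solution by \eqref{ALMOST}, has the stated H\"older regularity, and satisfies (i). Part (ii) follows from Theorem \ref{THM_R}(i).

For (iii), use $u_\eps$ as a test function in the martingale problem. By \eqref{ALMOST}, every payoff is at most $u_\eps(t,x)+\eta_\eps$. Conversely, fix $\eps$ and a time grid. At each grid time choose, as a Borel function of the position, a control that attains the supremum in \eqref{ALMOST} up to $\eps$, and keep it until the next grid time. For a constant control the coefficients are bounded and continuous, so a corresponding solution exists by the existence, selection and gluing theorems of \cite[Chapters 6 and 12]{SV}. The coefficients and the derivatives of $u_\eps$ are bounded and uniformly continuous. Hence, for a fine grid, the payoff is at least $u_\eps(t,x)-\eta_\eps-2\eps T$. We conclude by letting $\eps\to0$. \qed

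\section{Proofs of the technical results}\label{S6}

It remains to prove Proposition \ref{OSC}. Constants now depend only on $d,N,\Lambda$. A \emph{supersolution} is a lower semicontinuous viscosity solution of $\cL^-w\le0$. This class is preserved by left translations and by $w\mapsto w\circ\delta_r$ for $r\le1$. We write $|A|$ for the Haar measure, and $(f*f')(g)=\int f(z)f'(z^{-1}g)dz$.

\subsection{A barrier for small sets}

\begin{LEMME}\label{BARRIER}
Let $\eps\in(0,1)$, and let $A\subset\overline B_1$ be compact with $|A|<\eps$. There is $v\in C^\infty(G)$ with
\[
|v|\le C,\qquad\cL^-v\ge\log(1/\eps)\,\mathbf 1_A-C .
\]
\end{LEMME}

\begin{proof}
\textbf{Step 1: the frozen equation.} For $a\in\mathcal E$, the operator $L_a=Y_0+a:Y^2$ is left invariant and homogeneous of degree $2<Q$. It is hypoelliptic, and so is its transpose. By \cite[Theorem 2.1]{Fol}, it has a fundamental solution $\Gamma_a$, smooth away from $e$ and homogeneous of degree $2-Q$. By freeness, the substitution $Y_i\mapsto\sum_j(a^{1/2})_{ij}Y_j$, $Y_0\mapsto Y_0$, extends to an automorphism that commutes with the dilations. So $\Gamma_a$ is obtained from $\Gamma_I$ by a change of variables that depends smoothly on $a$, and all bounds are uniform on $\mathcal E$.

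Let $\psi$ range over a bounded set of smooth functions supported in $\overline B_2$, with $\int\psi=0$. Then $v=\psi*\Gamma_a$ solves $L_av=\psi$, and
\begin{equation}\label{ATOM}
|Y_Iv(g)|\le C_I(1+|g|)^{1-Q-|I|}\qquad\text{for all }I .
\end{equation}
For bounded $g$, put the derivatives on $\psi$. For large $g$, use $\int\psi=0$ and $|Y_I\Gamma_a(z^{-1}g)-Y_I\Gamma_a(g)|\le C|g|^{1-Q-|I|}$ for $|z|\le2$.

\textbf{Step 2: the sources.} Fix $\varphi\in C_c^\infty(B_1)$, nonnegative, of integral one and positive on $\overline B_{1/2}$. Set $\varphi_j=2^{jQ}\varphi\circ\delta_{2^j}$. Choose an open set $O$ with $A\subset O\subset B_2$ and $|O|\le\eps$, and then $J\ge1$ such that $B(g,2^{-J})\subset O$ for all $g\in A$. Define downwards, for $0\le j<J$,
\[
f_J=1+\eps^{-1}\mathbf 1_O,\quad f_j=f_{j+1}*\varphi_j,\qquad\kappa_J=\varphi_J,\quad\kappa_j=\kappa_{j+1}*\varphi_j .
\]
Put $\ell_j(g)=\int\kappa_j(g^{-1}y)\log f_j(y)dy$. Then $\ell_J\ge\log(1/\eps)\mathbf 1_A$, and $\ell_0\le C$ because $f_0\le1+\|\varphi\|_\infty$.

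With $R_j(y,z)=\big(f_{j+1}(y)/f_j(z)\big)^{1/2}$, let
\begin{align*}
h_j(z)&=\int\varphi_j(y^{-1}z)(R_j(y,z)-1)^2dy,\\
s_{j,z}(g)&=2\int\kappa_{j+1}(g^{-1}y)\,\varphi_j(y^{-1}z)\,(R_j(y,z)-1)\,dy .
\end{align*}
Since $\int\varphi_j(y^{-1}z)R_j^2\,dy=1$, we have $0\le h_j\le2$ and $\int s_{j,z}(g)dg=-h_j(z)$. Also $h_j$ vanishes outside $B_5$. The inequality $2(R-1)\ge\log R^2$ gives
\begin{equation}\label{TELE}
\int s_{j,z}(g)\,dz\ge\ell_{j+1}(g)-\ell_j(g).
\end{equation}

Set $\mu_J=0$ and $\mu_j=h_j+\frac34\mu_{j+1}$. Then $0\le\mu_j\le8$, and $\mu_j\le(4/3)^{j-i}\mu_i$ for $i\le j$. The sources are
\[
\psi_{j,z}(g)=s_{j,z}(g)+\mu_j(z)\varphi_j(z^{-1}g)-\tfrac34\mu_{j+1}(z)\varphi_{j+1}(z^{-1}g).
\]
Each has integral zero and is supported in $B(z,2^{1-j})$.

The kernel $\kappa_{j+1}$ is an average of left translates of $\varphi_{j+1}$ by elements of $B_{2^{-j-1}}$. Moreover $\int\varphi_j(y^{-1}z)|R_j-1|dy\le h_j(z)^{1/2}$. Hence the derivatives of $g\mapsto2^{-jQ}\psi_{j,z}(z\,\delta_{2^{-j}}g)$ of any given order are bounded by $C\mu_j(z)^{1/2}$, uniformly in $j$ and $J$. Summing \eqref{TELE}, we obtain
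\begin{equation}\label{GAIN}
\sum_{j<J}\int\psi_{j,z}\,dz\ge\log(1/\eps)\mathbf 1_A-C+\frac14\sum_{j<J}\mu_j*\varphi_j .
\end{equation}
The last sum will pay for all the errors below.

\textbf{Step 3: the construction.} Let $K\ge1$ be a large constant, and let $\cF$ be the mollification of $\cM^-$ at scale $K$. Then
\[
D\cF\in\mathcal E,\qquad|D^2\cF|\le C/K,\qquad|\cF-\cM^-|\le CK .
\]
Starting from $M_0=0$, define for $j=0,\dots,J-1$
\[
a_j=D\cF(M_j),\quad v_{j,z}=\psi_{j,z}*\Gamma_{a_j(z)},\quad v_j=\int v_{j,z}\,dz,\quad M_{j+1}=M_j+Y^2v_j .
\]
Let $v=\sum_jv_j$. By \eqref{ATOM} and scaling, with constants independent of $K$,
\begin{equation}\label{VJ}
|Y_Iv_{j,z}(g)|\le C_I\,\mu_j(z)^{1/2}\,2^{j(Q-2+|I|)}\big(1+2^j\dd(z,g)\big)^{1-Q-|I|}.
\end{equation}
So $v$ is smooth. For $|I|\le1$ the right side is at most $C2^{-j/2}\dd(z,g)^{3/2-Q-|I|}\mathbf 1_{B_5}(z)$, which is integrable in $z$. Hence $|v|+|Yv|\le C$.

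Apply Taylor's formula to $\cF(M_{j+1})-\cF(M_j)$, use $L_{a_j(z)}v_{j,z}=\psi_{j,z}$, and sum over $j$. We get
\begin{equation}\label{NEWTON}
Y_0v+\cF(Y^2v)\ge\cF(0)+\sum_j\int\psi_{j,z}\,dz-\frac CK\sum_j\mathcal R_j,
\end{equation}
where
\[
\mathcal R_j(g)=|Y^2v_j(g)|^2+\int|M_j(g)-M_j(z)|\,|Y^2v_{j,z}(g)|\,dz .
\]

\textbf{Step 4: the errors.} Put
\[
\Pi_j(g)=2^{jQ}(1+2^j|g|)^{-Q-1},\qquad\tilde\Pi_j(g)=2^{jQ}(1+2^j|g|)^{-Q-1/2},
\]
and $S_j=\mu_j^{1/2}*\Pi_j$, $T_j=\mu_j*\tilde\Pi_j$. By the Cauchy--Schwarz inequality, $S_j^2\le CT_j$. We also have $\tilde\Pi_i*\tilde\Pi_j\le C\tilde\Pi_i$ for $i\le j$. For $|g|\le2^{-i}$ this is immediate. Otherwise, split the integral according to which factor has an argument of norm at least $|g|/2$.

By \eqref{VJ} and the mean value inequality \cite[Chapter 1]{FS}, $|Y^2v_i|\le CS_i$ and
\[
|Y^2v_i(g)-Y^2v_i(z)|\le C\big(2^i\dd(z,g)\big)^{1/2}\big(S_i(g)+S_i(z)\big).
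\]
Since $(2^i|g|)^{1/2}\Pi_j(g)\le2^{(i-j)/2}\tilde\Pi_j(g)$, we find
\begin{align*}
\mathcal R_j&\le CT_j+C\sum_{i<j}2^{(i-j)/2}\big(S_i^2+S_i^2*\tilde\Pi_j+\mu_j*\tilde\Pi_j\big)\\
&\le CT_j+C\sum_{i<j}2^{(i-j)/2}T_i .
\end{align*}
Thus $\sum_j\mathcal R_j\le C\sum_jT_j$.

Finally, inspecting dyadic annuli gives $\tilde\Pi_j\le C\sum_{i=0}^j2^{(i-j)/2}\varphi_i+C2^{-j/2}$. As $\mu_j\le(4/3)^{j-i}\mu_i$ and $4/3<\sqrt2$, we deduce
\[
\sum_jT_j\le C\sum_i\mu_i*\varphi_i+C .
\]
We now fix $K$ so large that the errors in \eqref{NEWTON} are absorbed by the last term of \eqref{GAIN}, up to a constant. The lemma follows from $\cM^-\ge\cF-CK$ and $|Yv|\le C$.
\end{proof}

\begin{LEMME}\label{DENSE}
There is $\eps_0>0$ such that, if $w\ge0$ is a continuous supersolution near $\overline B_1$ and $|\{w\le1\}\cap B_1|\le\eps_0|B_1|$, then $w\ge1/4$ on $B_{1/2}$.
\end{LEMME}

\begin{proof}
Apply Lemma \ref{BARRIER} to $A=\{w\le1\}\cap\overline B_1$ with $\eps=2\eps_0|B_1|$. Set $\phi=\zeta/2+(v-C)/(8C)$, where $C$ is the constant of that lemma. Then $\phi\le1/2$ everywhere, $\phi\le0$ on $\partial B_1$, and $\phi\ge1/4$ on $B_{1/2}$. Since $\cL^-$ is superadditive, $\cL^-\phi>0$ on $A$ if $\eps_0$ is small. A positive maximum of $\phi-w$ over $\overline B_1$ would be attained at a point of $A\cap B_1$, which is impossible for a supersolution. Hence $w\ge\phi$.
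\end{proof}

\subsection{Propagation of positivity}

Let $\cS$ be the semigroup generated by $\exp(sY_0)$, $s\ge0$, and by $\exp(sY_i)$, $s\in\R$, $i\ge1$. It is invariant under dilations. It has non-empty interior, because the $Y_i$ generate $\fg$ \cite{Kre}. Dilating an interior point, we find $\vartheta\in G$ with
\[
\overline B_2\,\vartheta\,\overline B_2\subset\cS .
\]

\begin{LEMME}\label{PROPAG}
For each $\rho\in(0,1]$ there are $R,c>0$ with the following property. If $w\ge0$ is a supersolution in $B_R$, and $w\ge1$ on $B(h,\rho)$ for some $h\in\overline B(\vartheta,2)$, then $w>c$ on $\overline B_2$.
\end{LEMME}

\begin{proof}
Otherwise take counterexamples $w_n$ with $R=n$ and $c=1/n$. Along a subsequence, the lower relaxed limit $w$ of $\min(w_n,1)$ is a nonnegative supersolution on $G$. It vanishes at some $g\in\overline B_2$ and equals $1$ at some $h\in\overline B(\vartheta,2)$. Since $g^{-1}h\in\cS$, it suffices to show that the closed set $Z=\{w=0\}$ satisfies $Z\cS\subset Z$.

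We use the invariance theorem of Bony and Brezis \cite{Bon,Bre}. It states that $Z$ is forward invariant under a smooth field $V$ if $V(z)\cdot(y-z)\le0$ whenever $z$ is a Euclidean nearest point of $Z$ to $y$.

\emph{The fields $\pm Y_i$, $i\ge1$.} Moving $y$ towards $z$, we may assume that $z$ is the only nearest point. Suppose that $Y_i(z)\cdot(y-z)\ne0$ for some $i\ge1$. For $\lambda$ large, $\phi=e^{-\lambda|\cdot-y|_E^2}-e^{-\lambda|z-y|_E^2}$ satisfies $\cL^-\phi>0$ on a small closed ball around $z$. A small multiple $\eta\phi$ is at most $w$ on the boundary of this ball, and it equals $w$ at $z$. So $\eta\phi-w$ has an interior maximum, a contradiction. Thus $Z$ is invariant under these flows. By Chow's theorem, it is invariant under right multiplication by $\exp\xi$ for every $\xi$ in the Lie algebra generated by $Y_1,\dots,Y_d$.

\emph{The field $Y_0$.} Let $\chi\ge0$ be smooth, with $\chi(e)=0$ and $\chi(g)=|g|$ outside $B_1$. For $C$ large, the function
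\[
\phi=1+Ct-\chi-\frac1{2(1+t)}
\]
satisfies $\cL^-\phi>0$ on $\{t>-1\}$. The set $\{\phi\ge0,\ -1<t\le1\}$ is compact and $\phi(e)>0$. Let $\mathcal K=\{\phi\ge0,\ t=1\}$. A nonnegative supersolution that is positive on $\mathcal K$ dominates a small multiple of $\phi$ on that compact set, so it is positive at $e$.

Apply this to $w(z\,\delta_{\sqrt\tau}\,\cdot)$, for $z\in Z$ and $\tau\le1$. We find $k\in\mathcal K$ with $z\,\delta_{\sqrt\tau}k\in Z$. Write $k=\exp(Y_0+\xi+\xi')$, with $\xi\in\fg_1\oplus[\fg_1,\fg_1]$ and $\xi'$ of weight at least three. Then $k\exp(-\xi)=\exp(Y_0+\xi'')$, where $\xi''$ is bounded and of weight at least three. By the invariance already proved, $Z$ contains
\[
z\,\delta_{\sqrt\tau}\big(k\exp(-\xi)\big)=z\exp\big(\tau Y_0+O(\tau^{3/2})\big).
\]
Letting $\tau\to0$ gives $Y_0(z)\cdot(y-z)\le0$ at nearest points, as required.
\end{proof}

\subsection{Proof of Proposition \ref{OSC}}

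\begin{LEMME}[Growth lemma]\label{GROWTH}
There are $R>1$ and $c\in(0,1)$ such that, if $w\ge0$ is a continuous supersolution in $B_R$ and $|\{w>1\}\cap B(\vartheta,1)|\ge|B_1|/2$, then $w\ge c$ on $B_1$.
\end{LEMME}

\begin{proof}
Call a ball $B$ \emph{full at level $L$} if $|\{w\le L\}\cap B|\le\eps_0|B|$. By Lemma \ref{DENSE} and Lemma \ref{PROPAG} with $\rho=1/2$, there is $c_0\in(0,1)$ such that, for $r\le1$,
\begin{equation}\label{STEP}
B(z,r)\text{ full at level }L\quad\Longrightarrow\quad w>c_0L\ \text{ on }B(z\,\delta_r\vartheta^{-1},2r).
\end{equation}
We use this only for $z\in B(\vartheta,2)$, where it is valid if $R$ is large.

Let $n$ be an integer to be fixed. Put $\lambda=1+|\vartheta|$ and $r_*=1/(\lambda n)$, and consider the increasing open sets
\[
E_k=\{w>c_0^k\}\cap B(\vartheta,1+k/n),\qquad0\le k\le n .
\]
For $k<n$ and $z\in E_k$, choose $l\ge1$ so large that $B(z,2^{-l}r_*)\subset E_k$. For $0\le j\le l$ define
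\[
r_j=2^{j-l}r_*,\qquad z_0=z,\qquad z_{j+1}=z_j\,\delta_{r_j}\vartheta^{-1},\qquad B^j=B(z_j,r_j).
\]
Then $\dd(z,z_j)\le|\vartheta|r_j$. Hence $B^j\subset B(\vartheta,1+(k+1)/n)$ and $z\in B(z_j,\lambda r_j)$.

Suppose first that, for some $k$ and $z$, the ball $B^{l-1}$ is full at level $c_0^k$. By \eqref{STEP}, $w>c_0^n$ on $B^l$. Lemma \ref{PROPAG} with $\rho=r_*$ then gives the conclusion.

Otherwise, for each $k<n$ and $z\in E_k$, let $B^j$ be the first ball that is not full at level $c_0^k$. Here $j\ge1$, so $B^j\subset E_{k+1}$ by \eqref{STEP}, and $|B^j\setminus E_k|\ge\eps_0|B^j|$. The $\lambda$-dilates of these balls cover $E_k$. By Vitali's lemma there is a disjoint subfamily of the $B^j$ whose total measure is at least $(5\lambda)^{-Q}|E_k|$. Therefore
\[
|E_{k+1}|\ge\big(1+\eps_0(5\lambda)^{-Q}\big)|E_k|,\qquad0\le k<n .
\]
This contradicts $|E_0|\ge|B_1|/2$ and $|E_n|\le|B_2|$ if $n$ is fixed large enough.
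\end{proof}

Let $\lU,\uU$ be as in Proposition \ref{OSC}, and let $Rs\le r$. Suppose that $L:=(o(Rs)-\omega)/2$ is positive. The functions
\[
w_1=\lU\circ\delta_s-\inf_{B_{Rs}}\lU,\qquad w_2=\sup_{B_{Rs}}\uU-\uU\circ\delta_s
\]
are nonnegative on $B_R$ and satisfy $\cL^-w_i\le\kappa s^2$. They also satisfy $w_1+w_2\ge2L$. So one of them, say $w_i$, is at least $L$ on half of $B(\vartheta,1)$.

The function $w_i+\kappa s^2(\sup_{B_R}|t|-t)$ is a nonnegative supersolution. Lemma \ref{GROWTH}, applied after dividing by $L/2$, gives $w_i\ge cL/2-C\kappa s^2$ on $B_1$. Hence
\[
(o(s)-\omega)^+\le(1-c/4)\,(o(Rs)-\omega)^++C\kappa s^2 .
\]
This is trivially true when $L\le0$ as well. Iterating along the radii $R^{-j}r$ proves the proposition for any $\alpha_0\in(0,1)$ with $R^{-\alpha_0}>1-c/4$. \qed

\end{document}
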